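\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{\mathsf{q}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\nE}{\#\mathrm{E}}
\newcommand{\nV}{\#\mathrm{V}}
\newcommand{\diam}{\operatorname{diam}}

\title{The minimal spanning tree of random planar maps \emph{via} percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the growth exponent of the minimal spanning tree of critical Boltzmann planar maps in the dilute and generic regimes $\alpha\in(3/2,2]$. If the map has $n$ edges, then the diameter of the tree is $n^{\chi+o(1)}$, with
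\[\chi=\frac{2\alpha-3}{2\alpha}\,(1+\theta),\]
where $\theta$ is the growth rate of an explicit Feynman--Kac functional which depends only on $\alpha$. For uniform quadrangulations, we show that $0.389<\chi<1/2$. The proof rests on an exact formula for the mean length of the branch joining two boundary points, obtained by viewing bond percolation on a Boltzmann map as a free Brownian motion.
\end{abstract}

\section{Introduction and main results}

Give the edges of a finite connected graph independent uniform labels in $[0,1]$. Its \emph{minimal spanning tree} is the spanning tree with the smallest total label. This tree is built from the Bernoulli bond percolation models of all parameters at once, and the length of its branches is dictated by the whole near-critical window. In this work we compute the exponent of this length on random planar maps.

We consider bipartite Boltzmann maps, in which a face of degree $2k$ has weight $q_k$. We assume that the partition function $W^{(k)}$ of maps with perimeter $2k$ satisfies
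\begin{equation}\label{eq:type}
W^{(k)}\underset{k\to\infty}{\sim}c\,r^{-k}k^{-\alpha-1/2}\qquad\text{for some }\alpha\in(3/2,2].
\end{equation}
These are the discrete stable maps on which Curien and Richier \cite{CR} studied percolation, without slowly varying corrections. The case $\alpha=2$ contains uniform quadrangulations and, more generally, all critical weights for which a typical face degree has finite variance. We set
\[\beta:=\alpha-\tfrac12\in(1,\tfrac32]\qquad\text{and}\qquad\kappa:=\frac{\beta}{\beta-1}.\]

The exponent is expressed through the following objects. For $s>0$, let $e_s:=\min_{\zeta>0}(\zeta^\beta-s\zeta)$. For $y<e_s$, let $\zeta_s(y)$ be the solution of
\[\zeta^\beta-s\zeta=y,\qquad 0<\arg\zeta<\pi/\beta,\]
extended by continuity at $y=e_s$. Let $(\cY_s:s\geq1)$ be the Markov process, with $\cY_s\leq e_s$, whose transition density from $(s,y)$ to $(s',y')$ is
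\begin{equation}\label{eq:density}
\frac1\pi\,\frac{(s'-s)\operatorname{Im}\zeta_{s'}(y')}{|y'-y+(s'-s)\zeta_{s'}(y')|^2}.
\end{equation}
Let $\cY'$ be an independent copy of $\cY$, and put
\begin{equation}\label{eq:theta}
\cU_s(y,y'):=4\operatorname{Re}\frac{\zeta_s(y)-\zeta_s(y')}{y-y'},\qquad
\theta:=\lim_{S\to\infty}\frac{1}{\log S}\log\E\left[\exp\int_1^S\cU_s(\cY_s,\cY'_s)\dd s\right].
\end{equation}
We will see that this limit exists, is positive, and does not depend on the starting points.

\begin{theorem}\label{th:main}
Assume \eqref{eq:type}. Let $T_n$ be the minimal spanning tree of a $\q$-Boltzmann map conditioned to have $n$ edges, equipped with its own graph distance, and let
\[\chi:=\frac{2\alpha-3}{2\alpha}\,(1+\theta).\]
Then for every $\varepsilon>0$, along the values of $n$ for which the conditioning makes sense,
\[\P\left(n^{\chi-\varepsilon}\leq\diam(T_n)\leq n^{\chi+\varepsilon}\right)\underset{n\to\infty}{\longrightarrow}1,\]
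and the convergence is faster than any power of $n$.
\end{theorem}

In particular, the exponent exists and depends on the weights only through $\alpha$. Formula \eqref{eq:theta} also lends itself to explicit estimates.

\begin{proposition}\label{prop:bounds}
When $\alpha=2$, for instance for uniform quadrangulations, we have
\[0.3892\ldots=\frac94-\frac{27\sqrt3}{8\pi}\leq\chi<\frac12.\]
\end{proposition}

\begin{remark}
By \cite{CR}, critical percolation clusters are discrete stable maps with the dual parameter $\alpha'=1/2+1/\beta$. The exponent $1/\beta$ appears above through $|\zeta_s(y)|\sim|y|^{1/\beta}$. The near-critical window has width $n^{-(2\alpha-3)/(2\alpha)}$, so that the value $\theta=0$ would count the cut-edges of a large critical cluster. The number $\theta$ measures how fast new cut-edges are created when edges are removed.

For $\alpha=2$, the exponent $\chi$ thus lies strictly between $3/8$, the value that \cite{CR,LGM} suggest for shortest paths in critical clusters, and $1/2$, the value for uniform plane trees. We do not obtain a closed form for $\theta$, and we do not prove that the rescaled tree converges.
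\end{remark}

\paragraph{Context.} On the complete graph, the minimal spanning tree has diameter of order $n^{1/3}$ \cite{ABR} and a metric scaling limit \cite{ABGM}. On the triangular lattice, Garban, Pete and Schramm \cite{GPS} constructed its scaling limit as a collection of curves, following \cite{ABNW}. This limit does not record the length of the branches, and the value of the length exponent comes from simulations \cite{WW}. Even for shortest paths in critical percolation, the existence of an exponent is recent \cite{DMMY} and no formula is known. To our knowledge, the exponent of the minimal spanning tree had not been identified for any model of random planar maps.

Percolation on random maps has been studied with the peeling process \cite{Angel,AC}, and through the observation that clusters are Boltzmann maps \cite{BCM,CR}. We use the latter, as well as the exploration algorithm of \cite{CR}. Branching perimeter processes appear in \cite{BBCK} and, for percolated triangulations, in \cite{GKK}. The treatment of percolation on maps by Gaussian matrix integrals goes back to Kazakov \cite{Kaz}. The Markov process attached to free Brownian motion is due to Biane \cite{B97,B98}, and time reversals of free diffusions were studied in \cite{Dab}.

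Our strategy is to remove the edges in decreasing order of their labels. The branch between two boundary points is then cut into more and more pieces, and its length is the total number of cuts. Each piece is described by two boundary lengths, so that the mean number of cuts solves a linear equation. The key observation is that, in spectral variables, this equation becomes a Feynman--Kac equation for two \emph{independent} copies of Biane's process (Theorem \ref{th:FK}).

\medskip
Section \ref{sec:maps} gathers background on Boltzmann maps. In Section \ref{sec:perco} we describe the percolation process and two ways of exploring it. Section \ref{sec:cuts} contains the exact formula and its asymptotic analysis. We prove Theorem \ref{th:main} in Section \ref{sec:proof}, and Proposition \ref{prop:bounds} in Section \ref{sec:generic}.

\medskip
\noindent\textbf{Notation.} We write $x\lesssim y$ if $x\leq Cy$ for a constant $C$, and $x\asymp y$ if also $y\lesssim x$. A quantity is \emph{negligible} if it is $O(n^{-m})$ for every $m$. Divided differences are denoted by $\varphi[y,y']=(\varphi(y)-\varphi(y'))/(y-y')$, and by $\varphi[y,y',z]$ at the next order.

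\section{Boltzmann maps}\label{sec:maps}

\subsection{Maps with a boundary}

A \emph{disc} is a rooted bipartite map whose root face is regarded as external and receives no weight. Its boundary need not be simple. Its \emph{perimeter} is the number of edge \emph{sides} along the external face. We write $w(\m)$ for the weight of $\m$, $\P^{(k)}$ for the Boltzmann law on discs of perimeter $2k$, and $\P^{(k)}_\bullet$ for the law on discs with a marked vertex. We use the following standard facts, see \cite{BBG,Budd,BC,Curien}.

For any admissible weight sequence, let $Z(u)$ be the smallest positive solution of $Z=u+\sum_j\binom{2j-1}{j}q_jZ^j$. Then
\[W^{(k)}=\binom{2k}{k}\int_0^1Z(u)^k\dd u,\]
the pointed partition function is $\binom{2k}{k}Z(1)^k$, and the number of edges is integrable under $\P^{(k)}$. Thus $W^{(k)}$ is the moment of order $2k$ of an even probability measure with support $[-\gamma,\gamma]$, where $\gamma^2=4Z(1)$. By the \emph{one-cut lemma}, the Stieltjes transform $R$ of this measure is continuous up to both sides of the support, and
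\begin{equation}\label{eq:onecut}
R(y+i0)+R(y-i0)=y-\sum_{j\geq1}q_jy^{2j-1},\qquad|y|\leq\gamma.
\end{equation}
If $q_j>0$ for some $j\geq2$, convexity gives $1-u\gtrsim(Z(1)-Z(u))^2$ near $u=1$, and therefore
\begin{equation}\label{eq:crude}
W^{(k)}\gtrsim\gamma^{2k}k^{-5/2}.
\end{equation}
The constant is uniform as long as $Z(1)$ is bounded and this $q_j$ is bounded from below.

Under \eqref{eq:type} we have $\gamma^2=1/r$, and $\nV/k^\alpha$ converges in law under $\P^{(k)}$ to a positive variable. Moreover, the probability that a $\q$-Boltzmann map has $n\geq2$ edges is either zero or at least $n^{-C}$.

\subsection{Peeling process}

Set $\bar W(k):=r^kW^{(k)}\asymp k^{-\beta-1}$ and $h(k):=4^{-k}\binom{2k}{k}\asymp k^{-1/2}$. For $j\geq0$, let $\nu(j):=q_{j+1}r^{-j}$ and $\nu(-j-1):=2r\bar W(j)$. Then $\nu$ is a centered probability measure, and $j^\beta\nu([j,\infty))$ has a finite limit \cite{Curien}.

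To \emph{peel} a side is to delete its edge. Under $\P^{(k)}$ there are two cases.
\begin{itemize}
\item The edge is not a bridge, and the half-perimeter becomes $k+j$. This has probability $\nu(j)\bar W(k+j)/\bar W(k)$.
\item The edge is a bridge, and the components on its left and right have half-perimeters $j$ and $k-1-j$. This has probability $r\bar W(j)\bar W(k-1-j)/\bar W(k)$.
\end{itemize}
Given their perimeters, the components are independent Boltzmann discs. Under $\P^{(k)}_\bullet$, the half-perimeter $P_1$ of the component of the marked vertex equals $k+j\geq 0$ with probability $\nu(j)h(k+j)/h(k)$.

\begin{lemma}\label{lem:lyap}
For $\vartheta\in(0,1)$, there is $c>0$ such that $\E^{(k)}_\bullet[h(P_1)^{-\vartheta}]\leq(1-ck^{-\beta})h(k)^{-\vartheta}$ for all $k\geq1$.
\end{lemma}

\begin{proof}
The variable $X=h(k)/h(P_1)$ has mean at most $1$. It is bounded by a constant $x_0<1$ on the event $\{P_1\leq k/2\}$, whose probability is $\gtrsim k^{-\beta}$. By strict concavity, $X^\vartheta\leq1+\vartheta(X-1)-c\one_{X\leq x_0}$.
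\end{proof}

\section{Bond percolation and explorations}\label{sec:perco}

An edge is \emph{open at time $t\geq0$} if its label is less than $1/(1+t)$. All edges are open at time $0$, and each one closes at rate $1/(1+t)$. An edge belongs to the minimal spanning tree $T$ if and only if it is a bridge of its cluster just before it closes. This has two consequences.
\begin{itemize}
\item The restriction of $T$ to a cluster is the minimal spanning tree of this cluster.
\item An edge of $T$ remains in the minimal spanning tree of its component when other edges are deleted or have their labels raised.
\end{itemize}

\subsection{Percolation is a free convolution}

Let $b(\m)$ be the number of edges having both sides on the boundary of $\m$, and let
\[W_t(L):=\sum_{\m\text{ of perimeter }L}w(\m)(1+t)^{b(\m)},\qquad R_t(x):=\sum_{L\geq0}W_t(L)x^{-L-1}.\]
We denote by $\mathbb D_t(L)$ the law of a labelled Boltzmann disc of perimeter $L$, conditioned on all its boundary edges being open at time $t$. The underlying map has weight $w(\m)(1+t)^{b(\m)}$.

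By \cite[Section 3.1]{CR}, the cluster of the boundary under $\mathbb D_t(L)$ is a Boltzmann disc for an admissible sequence $\tilde\q$ which depends on $t$. It satisfies $\tilde q_k\geq(1+t)^{-k}q_k$ and $W_t(2k)=(1+t)^kW^{(k)}_{\tilde\q}$. Hence $R_t$ is the Stieltjes transform of an even probability measure $\rho_t$, with support $[-\gamma_t,\gamma_t]$. Put $g_k:=(1+t)^{-k}\tilde q_k$ and
\[v_t(y):=\frac{y}{1+t}-\sum_{k\geq1}g_ky^{2k-1},\qquad u_t:=-v_t',\qquad U_t(y,y'):=-2v_t[y,y'].\]
Then $R_t(y+i0)+R_t(y-i0)=v_t(y)$ on the support, by \eqref{eq:onecut}. Tutte's equation reads
\begin{equation}\label{eq:tutte}
\int v_t\varphi\dd\rho_t=\iint\varphi[y,z]\,\rho_t(\mathrm dy)\rho_t(\mathrm dz)\qquad\text{for every polynomial }\varphi.
\end{equation}
Since $g_k\geq0$, the function $u_t$ is even and convex, $U_t$ is nondecreasing in each variable on $[0,\gamma_t]^2$, and
\begin{equation}\label{eq:Umono}
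-2\leq U_t(y,y')\leq U_t(|y|,|y'|),\qquad U_t(y,y')\leq u_t(y)+u_t(y').
\end{equation}

Expand $(1+t)^{b(\m)}$ as a sum over sets of boundary bridges, and cut the map along these bridges. This gives
\begin{equation}\label{eq:burgers}
R_t(x)=R_0(x-tR_t(x)),\qquad\partial_tW_t(L)=\frac L2\sum_lW_t(l)W_t(L-2-l).
\end{equation}
In other words, $\rho_t$ is the free convolution of $\rho_0$ with the semicircle law of variance $t$. With $x_t(z):=z+tR_0(z)$, we have $\gamma_t=\min_{z\geq\gamma_0}x_t(z)$, and $R_t(x_t(z))=R_0(z)$ for $z$ to the right of the minimizer \cite{B97}.

By \cite{B98}, there is a Markov process $(Y_t)$ whose kernels $P_{s,t}$ satisfy $\rho_sP_{s,t}=\rho_t$ and
\begin{equation}\label{eq:biane}
\int\frac{P_{s,t}(y,\mathrm dy')}{x_t(z)-y'}=\frac1{x_s(z)-y}.
\end{equation}
These kernels map the support of $\rho_s$ to that of $\rho_t$, and they preserve polynomials. Their generator is $\cL_t\varphi(y)=\int\varphi[y,y,z]\rho_t(\mathrm dz)$.

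Define
\[t_c:=1/|R_0'(\gamma_0)|,\qquad t_1:=t_c+1,\qquad\gamma_t^*:=x_t(\gamma_0).\]
One checks from \cite[Section 3.2]{CR} that $1/(1+t_c)$ is the percolation threshold. From now on, $t\leq t_1$.

\begin{lemma}\label{lem:R}
Uniformly in $t$ and in bounded $\lambda>0$, the following holds.
\begin{enumerate}
\item If $\lambda\geq(t-t_c)_+^\kappa$, then $|R_t'(\gamma_t+\lambda)|\lesssim\lambda^{-1/\kappa}$.
\item If $\sigma=t_c-t>0$, then $\gamma_t=\gamma_t^*$, $|R_t'(\gamma_t)|=1/\sigma$, and
\[\rho_t([\gamma_t-\lambda,\gamma_t])\lesssim(\lambda/\sigma)^{\beta+1},\qquad u_t(y)\leq\min\left(2/\sigma,\,C(\gamma_t-|y|)^{-1/\kappa}\right).\]
\item If $\tau=t-t_c>0$, then $\gamma_t^*-\gamma_t\asymp\tau^\kappa$ and $|R_t'(\gamma_t+\tau^\kappa)|\asymp1/\tau$. For $x\in[\gamma_t,\gamma_t^*]$, the series $v_t(x)$ converges to $R_0(z_+)+R_0(z_-)$, where $z_\pm\geq\gamma_0$ are the two solutions of $x_t(z)=x$.
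\end{enumerate}
In all cases, $v_t(\gamma_t^*)-R_t(\gamma_t^*)=R_0(\gamma_0)$.
\end{lemma}

\begin{proof}
Write $z=\gamma_0+\varrho$. By \eqref{eq:type}, we have $R_0''(z)\sim c\varrho^{\beta-2}$ as $\varrho\to0$, so that
\begin{equation}\label{eq:expansion}
x_t(z)-\gamma_t^*=\frac{t_c-t}{t_c}\,\varrho+c_1t\varrho^\beta(1+o(1))
\end{equation}
for some $c_1>0$, and this expansion can be differentiated twice. At the point $x_t(z)$ we have $R_t'=R_0'/x_t'$ and $R_t''=R_0''/(x_t')^3$. In the setting of the first item, the point $x_t(z)=\gamma_t+\lambda$ has $\varrho\lesssim\lambda^{1/\beta}$, and $x_t'(z)\geq\lambda/\varrho$ by convexity. This proves the first item. The first two claims of the third item follow from \eqref{eq:expansion} as well.

If $\sigma>0$, then $x_t$ is increasing and
\begin{equation}\label{eq:lambda}
x_t'(z)\asymp\sigma+\varrho^{\beta-1},\qquad\lambda=x_t(z)-\gamma_t\asymp\varrho(\sigma+\varrho^{\beta-1}).
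\end{equation}
Hence $\rho_t([\gamma_t-\lambda,\gamma_t])\lesssim\lambda^3R_t''(\gamma_t+\lambda)\lesssim\varrho^{\beta+1}\lesssim(\lambda/\sigma)^{\beta+1}$. To bound $u_t$, let $\phi_\lambda$ be a fixed smooth probability density, rescaled so as to be supported in $[\gamma_t-\lambda,\gamma_t-\lambda/2]$. On the support of $\rho_t$, the function $v_t$ is twice the Hilbert transform of $\rho_t$. Therefore
\[u_t(\gamma_t-\lambda)\leq\int\phi_\lambda u_t=2\int\rho_t(\mathrm dy')\ \mathrm{p.v.}\!\int\frac{\phi_\lambda'(y)}{y-y'}\dd y.\]
The inner integral is $O((\lambda+\gamma_t-y')^{-2})$, and it tends to $(\gamma_t-y')^{-2}$ as $\lambda\to0$. This gives $u_t(\gamma_t-\lambda)\lesssim|R_t'(\gamma_t+\lambda)|$ and $u_t(\gamma_t)=2/\sigma$.

If $\tau>0$, then $x_t$ has a non-degenerate minimum in $(\gamma_0,\infty)$. The symmetric function $R_0(z_+)+R_0(z_-)$ is analytic near $[\gamma_t,\gamma_t^*)$. On the left of $\gamma_t$ it equals $R_t(y+i0)+R_t(y-i0)=v_t(y)$. We conclude by Pringsheim's theorem and monotone convergence. The last identity follows, since $z_-=\gamma_0$ when $x=\gamma_t^*$. For $t\leq t_c$ it is just $v_t(\gamma_t)=2R_t(\gamma_t)$.
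\end{proof}

In particular, $U_t$ is bounded on the support of $\rho_t\otimes\rho_t$, locally uniformly in $t\neq t_c$.

\subsection{The process of pieces}

Start from a disc, which is the only \emph{piece} at time $0$. Whenever a boundary edge of a piece closes, we do the following.
\begin{itemize}
\item If this edge is a bridge, the piece splits into two pieces.
\item Otherwise, the external face merges with an inner face of the cluster of the boundary. We delete the edge and everything inside this face.
\end{itemize}
Every vertex on the boundary of the initial disc stays on the boundary of some piece.

\begin{lemma}\label{lem:markov}
Given the past of the boundaries, the pieces at time $t$ are independent, with laws $\mathbb D_t(L)$. In a piece of perimeter $L$, each side is replaced by $2k-1$ sides at rate $g_kW_t(L+2k-2)/W_t(L)$. Each pair of sides separated by $l$ and $L-2-l$ other sides is cut as a bridge at rate $W_t(l)W_t(L-2-l)/W_t(L)$.
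\end{lemma}

\begin{proof}
Conditioning $\mathbb D_s(L)$ on no boundary edge closing before time $t$ gives $\mathbb D_t(L)$. At a jump, the weight of the configuration is the product of a factor for the deleted part and of the weights of the new pieces, whose only constraint is that their boundary edges are open. This gives the laws. By the peeling probabilities for $\tilde\q$, the two local configurations have probabilities equal to $1+t$ times the announced rates, and the edge closes at rate $1/(1+t)$.
\end{proof}

By \eqref{eq:tutte} and \eqref{eq:burgers}, the total jump rate of a piece is
\begin{equation}\label{eq:total}
\frac{L}{1+t}-\frac{\partial_tW_t(L)}{W_t(L)}.
\end{equation}

Fix a small $\eta>0$, and define
\[\tau_n:=n^{-(\beta-1)/\alpha},\qquad\bar\tau(t):=\max(t-t_c,\tau_n).\]
A piece of perimeter $L$ at time $t$ is \emph{tame} if $L\leq2n$ and if, in the case $t\geq t_c/2$, we also have $L<n^\eta\bar\tau(t)^{-\kappa}$.

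\begin{lemma}\label{lem:tame}
The sum $S_t:=\sum(\gamma_t^*)^L/W_t(L)$ over all pieces is a supermartingale. Moreover, the $\P^{(k)}$-probability that $\nE\leq n$ and that some piece fails to be tame before time $t_1$ is negligible, uniformly in $k$.
\end{lemma}

\begin{proof}
Write $x=\gamma_t^*$, so that $\dot x=R_0(\gamma_0)$. By Lemma \ref{lem:markov} and \eqref{eq:total}, the drift of one term of $S_t$, multiplied by $W_t(L)$, is
\[Lx^{L-1}\Big(\dot x-v_t(x)+\sum_{l\leq L-2}W_t(l)x^{-l-1}\Big)\leq Lx^{L-1}\big(\dot x-v_t(x)+R_t(x)\big)=0.\]

Let $W_t^u$ and $R_t^u$ be defined with an additional weight $u=1-1/n$ per vertex. The first equation of \eqref{eq:burgers} still holds for $R^u_t$. By monotone iteration, $R_t^u$ is bounded by $R_0(\gamma_0)$ at the point $\gamma_0+tR_0^u(\gamma_0)$. Discs with half-perimeter at least $n^{1/\alpha}$ have at least $n$ vertices with probability bounded from below, so
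\[R_0(\gamma_0)-R_0^u(\gamma_0)\gtrsim\sum_{k\geq n^{1/\alpha}}k^{-\beta-1}\asymp\tau_n^\kappa.\]
Together with $W_t(L)\leq\gamma_t^L$ and Lemma \ref{lem:R}, this shows that
\[W_t^u(L)\lesssim(\gamma_t^*)^L\exp(-cL\bar\tau(t)^\kappa)\qquad\text{for }t\geq t_c/2.\]
Stop at the first time $t\geq t_c/2$ when some piece has $L\geq n^\eta\bar\tau(t)^{-\kappa}$. The conditional probability that this piece has at most $n+1$ vertices is $\lesssim W_t^u(L)/W_t(L)\lesssim S_te^{-cn^\eta}$. We conclude by optional stopping, since we may assume $k\leq n$, and then $S_0\lesssim n^{\beta+1}$.
\end{proof}

\subsection{Peeling exploration at a fixed time}\label{sec:explo}

We recall the exploration of \cite[Algorithm 1]{CR}, adding a rule for the labels. Fix $t$ and $p=1/(1+t)$. Each edge carries a number $N$ of marks, with $\P(N\geq j)=p^j$. We have $N\geq1$ if and only if the edge is open at time $t$, and given this information, $N$ is independent of the label.

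In a disc of perimeter $2k$, declare $k$ consecutive sides \emph{black} and the others \emph{free}. At each step, examine the free side at the left end of the black arc.
\begin{itemize}
\item If its edge has a mark, remove one mark and turn the side black. If this was the last mark, replace the label by an independent uniform variable in $(p,1)$.
\item Otherwise, peel the side. Any new sides are free.
\end{itemize}
Suppose that the peeled edge is a bridge. If its other side is free, then an entirely free component is cut off. If its other side is black, then an entirely black component is cut off. The remaining component inherits the rest of the two arcs, the black one being possibly reduced to a corner. We continue in this component as long as it has a free side.

Call a vertex \emph{black} if it is an end of a side which has been black. The following properties hold by induction.
\begin{enumerate}
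\item[(E1)] Given their perimeters, the components are independent Boltzmann discs with i.i.d.\ uniform labels. This is the lack of memory of $N$. Labels have only been raised.
\item[(E2)] A deleted edge has a black end, and an edge which has lost a mark has two. In particular, a deleted edge with a non-black end was closed.
\item[(E3)] Every black vertex is joined to the initial black arc by an open path, and both ends of this path lie on the boundary of the same piece at time $t$. Indeed, faces are merged with the external one only across closed edges.
\end{enumerate}

\begin{lemma}\label{lem:walk}
Assume that $0\leq t-t_c\leq Ck^{1-\beta}$. There is $c>0$ such that, for $k$ large, each of the following events has probability at least $c$.
\begin{enumerate}
\item Under $\P^{(k)}_\bullet$, the marked vertex stays in the explored component while $ck^\beta$ edges are peeled, and the half-perimeter stays in $[k/2,2k]$ meanwhile.
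\item Under $\P^{(k)}$, a free component is cut off which has half-perimeter in $[ck,k]$ and contains no vertex of the initial boundary.
\item Under $\P^{(k)}$, some piece at time $t$ has perimeter at least $ck^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(B,F)$ be the lengths of the black and free arcs. Consider the random walk whose increments are $(1,-1)$ with probability $p$, $(0,2j)$ with probability $(1-p)\nu(j)$, and each of $(0,-2j-2)$ and $(-2j-1,-1)$ with probability $(1-p)\nu(-j-1)/2$, for $j\geq0$. The probability of a trajectory of $(B,F)$ is its probability for this walk, multiplied by the ratio of the final and initial values of $\bar W$ (or of $h$, in the pointed case). This ratio is bounded from below for trajectories in $[k/2,3k/2]^2$. It thus suffices to work with the walk.

The sum $B+F$ is centered, and the mean increment of $B$ is $p-(1-p)/t_c=O(k^{1-\beta})$. After rescaling time by $k^\beta$ and space by $k$, each coordinate converges along subsequences to a $\beta$-stable process with negative jumps and bounded drift. Take $\varepsilon$ small. Up to time $\varepsilon k^\beta$, the walk stays in the box with probability close to $1$. This gives the first item. By scaling, the next two events occur before this time with probability bounded from below, independently of $\varepsilon$.

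First, $F$ makes a negative jump of order $\varepsilon^{1/\beta}k$ and lands strictly above its running minimum. Each initial boundary vertex of the explored component has a corner either on the black arc, or on the free arc at a height not exceeding this minimum. So the component which is cut off contains no such vertex.

Second, $B$ makes an excursion above its running minimum with duration of order $\varepsilon k^\beta$. During such an excursion no side of the initial black arc is swallowed. Hence the sides which turn black all belong to one cluster, and by (E3) they lie on the boundary of one piece.
\end{proof}

\section{Cut edges in near-critical clusters}\label{sec:cuts}

\subsection{An exact formula}

Mark two corners of a piece, splitting its boundary into arcs of lengths $i$ and $j$. When a bridge with both sides on the same arc closes, we keep only the piece containing the marks. When a bridge with one side on each arc closes, we say that there is a \emph{cut}. We then keep both pieces, and mark the ends of the bridge. The cuts are exactly the edges of the branch of $T$ between the two initial marks.

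Let $H_{s,t}(i,j)$ be the mean number of cuts during $[s,t]$, starting from $\mathbb D_s(i+j)$. With $Y,Y'$ two independent copies of Biane's process, set
\[J_{s,t}(y,y'):=\E\left[\exp\int_s^tU_{r}(Y_r,Y'_r)\dd r\ \Big|\ Y_s=y,\ Y'_s=y'\right],\qquad f_{s,t}:=\int_s^tJ_{s,r}\dd r.\]

\begin{theorem}\label{th:FK}
If $t_c\notin[s,t]$ and $L=i+j$ is even, then
\[H_{s,t}(i,j)=\frac1{W_s(L)}\iint f_{s,t}\,\Phi_{i,j}\dd\rho_s\dd\rho_s,\qquad\Phi_{i,j}(y,y'):=\frac{(y^i-y'^i)(y^j-y'^j)}{(y-y')^2}\geq0.\]
\end{theorem}

\begin{proof}
\emph{Time reversal.} Let $\cA_s\varphi:=\cL_s\varphi-v_s\varphi'$. We have the product rule
\begin{equation}\label{eq:product}
\cL_s(\varphi\psi)(y)=\varphi\,\cL_s\psi+\psi\,\cL_s\varphi+\int\varphi[y,z]\psi[y,z]\rho_s(\mathrm dz).
\end{equation}
Applying \eqref{eq:tutte} to $\varphi'\psi$ and symmetrizing, we find
\[\int v_s\varphi'\psi\dd\rho_s=2\int\psi\,\cL_s\varphi\dd\rho_s+\iint\varphi[y,z]\psi[y,z]\dd\rho_s\dd\rho_s.\]
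Hence, for polynomials $\varphi$ and $\psi$,
\[\partial_s\int\varphi\,P_{s,r}\psi\dd\rho_s=-\int(\cA_s\varphi)\,P_{s,r}\psi\dd\rho_s.\]
In integrated form, this extends to bounded measurable $\psi$, and to two variables. Now let $m_s(\Phi):=\iint\Phi f_{s,t}\dd\rho_s\dd\rho_s$. Duhamel's formula $f_{s,t}=\int_s^tP_{s,r}^{\otimes2}(1+U_rf_{r,t})\dd r$ yields, for every polynomial $\Phi(y,y')$,
\begin{equation}\label{eq:m}
\partial_sm_s(\Phi)+m_s\big((\cA_s^y+\cA_s^{y'}+U_s)\Phi\big)+\iint\Phi\dd\rho_s\dd\rho_s=0.
\end{equation}

\emph{Divided differences.} We have $(\cL\varphi)[y,y']=(\cL^y+\cL^{y'})\varphi[y,y']$, and
\[(v\varphi')[y,y']=\big(v(y)\partial_y+v(y')\partial_{y'}+v[y,y']\big)\varphi[y,y'].\]
Together with \eqref{eq:product}, this shows that for $\Phi=\varphi[y,y']\psi[y,y']$,
\[(\cA^y+\cA^{y'}+U)\Phi=(\cA\varphi)[y,y']\,\psi[y,y']+\varphi[y,y']\,(\cA\psi)[y,y']+2\int\varphi[y,y',z]\,\psi[y,y',z]\rho(\mathrm dz).\]
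Take $\varphi=y^i$ and $\psi=y^j$, and put $\Lambda_s(i,j):=m_s(\Phi_{i,j})$. Then \eqref{eq:m} becomes
\begin{align*}
0=\ &\partial_s\Lambda(i,j)-\frac{L}{1+s}\Lambda(i,j)+\sum_kg_k\big(i\,\Lambda(i+2k-2,j)+j\,\Lambda(i,j+2k-2)\big)\\
&+\sum_{l\leq i-2}(i-1-l)W(l)\Lambda(i-2-l,j)+\sum_{l\leq j-2}(j-1-l)W(l)\Lambda(i,j-2-l)\\
&+\sum_{\substack{i_1+i_2=i-1\\ j_1+j_2=j-1}}W(i_1+j_1)\big(2\Lambda(i_2,j_2)+W(i_2+j_2)\big).
\end{align*}
All series converge, because $u_s(\gamma_s)<\infty$.

\emph{Conclusion.} By Lemma \ref{lem:markov} and \eqref{eq:total}, the last display says that the number of cuts so far, plus the sum of $\Lambda/W$ over the marked pieces, is a local martingale. The rate of cuts of a piece is $\iint\Phi_{i,j}\dd\rho_s\dd\rho_s/W_s(L)$, and it is at most $L$. Since $f$ is bounded, we get $\Lambda/W\lesssim L$. The local martingale is thus dominated by a multiple of the number of edges of the initial disc, which is integrable. We conclude by comparing its expectations at times $s$ and $t$.
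\end{proof}

We will use the formula through the following bound. Let $w(y):=\gamma_s-|y|$ and $A\geq1$. For any symmetric $f\geq0$,
\begin{equation}\label{eq:general}
\frac1{W_s(L)}\iint f\,\Phi_{i,j}\dd\rho_s\dd\rho_s\lesssim A^2\sup_y\int\frac{f(y,y')\,\rho_s(\mathrm dy')}{(w(y')+1/L)^2}+L^5e^{-cA}\|f\|_\infty.
\end{equation}
Indeed, for $|y'|\leq|y|$ we have $\Phi_{i,j}\lesssim|y|^{L-2}\min\big(L,1/(|y|-|y'|)\big)^2$. If $w(y)\leq A/L$, this minimum is $\lesssim A/(w(y')+1/L)$, and we use $W_s(L-2)\leq W_s(L)$. If $w(y)>A/L$, we use \eqref{eq:crude}.

\subsection{The exponent $\theta$}

\begin{proposition}\label{prop:theta}
The limit \eqref{eq:theta} exists, is positive, and does not depend on the starting points. For every $\eta>0$ and every $A$ large enough, the following holds uniformly for $t_c<s\leq t\leq t_1$. With $I_s:=[\gamma_s-A(s-t_c)^\kappa,\gamma_s]\cap[0,\gamma_s]$,
\[\sup J_{s,t}\lesssim\left(\frac{t-t_c}{s-t_c}\right)^{\theta+\eta},\qquad\inf_{I_s\times I_s}J_{s,t}\gtrsim\left(\frac{t-t_c}{s-t_c}\right)^{\theta-\eta}.\]
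\end{proposition}

\begin{proof}
\emph{Scaling limit.} Let $\tau\to0$. Write $t=t_c+s\tau$ and $z=\gamma_0+a\zeta$, where $a^{\beta-1}=\tau/(c_1t_c^2)$. We measure positions from $\gamma_t^*$, in the unit $a\tau/t_c\asymp\tau^\kappa$. By \eqref{eq:expansion}, the point $x_t(z)$ converges in these coordinates to $X_s(\zeta):=\zeta^\beta-s\zeta$.

By \eqref{eq:biane}, the rescaled kernels converge weakly, along any convergent sequence of starting points. The limit satisfies
\begin{equation}\label{eq:limkernel}
\E\left[\frac1{X_{s'}(\zeta)-\cY_{s'}}\ \Big|\ \cY_s=y\right]=\frac1{X_s(\zeta)-y}.
\end{equation}
It is a probability kernel, because the right-hand side is equivalent to $1/X_{s'}(\zeta)$ as $\zeta\to\infty$. Stieltjes inversion gives the density \eqref{eq:density}.

By Lemma \ref{lem:R}, the function $(t_c/a)(2R_0(\gamma_0)-v_t)$ converges on $(e_s,0)$ to the sum $G_s(X)$ of the two positive solutions of $X_s(\zeta)=X$. Since the $g_k$ are nonnegative, these functions are locally bounded in the half-plane $\operatorname{Re}X<0$, so they converge there by Vitali's theorem. On $(-\infty,e_s]$, the analytic continuation of $G_s$ is $2\operatorname{Re}\zeta_s$. Thus $\tau U_t\to\cU_s$ locally uniformly.

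By \eqref{eq:Umono} and monotonicity, $\tau U_t$ is uniformly bounded and $\cU_s\geq0$. Moreover, $\tau U_t$ is small as soon as one of its arguments is at a large rescaled distance from $\pm\gamma_t$, because $\cU_s(e_s,y)\to0$ as $y\to-\infty$. It is also small when the two arguments are near opposite ends of the support. By \eqref{eq:biane}, a particle which starts far from an end of the support is still far from it at any fixed rescaled time, with high probability.

Let $\mathcal J(S)\geq1$ be the supremum over starting points of the expectation in \eqref{eq:theta}. Expanding the exponential, we conclude that $J_{t_c+\tau,t_c+S\tau}$ converges to this expectation along convergent starting points, and that
\begin{equation}\label{eq:limsup}
\limsup_{\tau\to0}\ \sup J_{t_c+\tau,t_c+S\tau}\leq\mathcal J(S).
\end{equation}
The convergence also holds if the final positions are restricted to a rescaled interval.

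\emph{The limit model.} The process $s^{-\kappa}\cY_s$ is homogeneous in the time $\log s$, and $s\,\cU_s(s^\kappa y,s^\kappa y')=\cU_1(y,y')$. So $\mathcal J$ is submultiplicative, and we may define $\theta$ as the limit of $\log\mathcal J(S)/\log S$. By \eqref{eq:limkernel}, the probability measure $\pi$ with
\[\int\frac{\pi(\mathrm dy)}{X_1(\zeta)-y}=\zeta^{-\beta}\]
is stationary. Jensen's inequality then gives
\begin{equation}\label{eq:jensen}
\theta\geq\iint\cU_1\dd\pi\dd\pi>0.
\end{equation}

Let $Q$ be the Feynman--Kac kernel of the homogeneous pair over a time $\log2$. Fix $\eta<\theta$, and let $K=[e_1-A',e_1]^2$ be so large that $Q1\leq2^\eta$ outside $K$. Decomposing at the first and last visits to $K$, we get
\[2^{N\theta}\leq\sup Q^N1\lesssim N^2\max_{j\leq N}2^{\eta(N-j)}\sup_KQ^j(\cdot,K).\]
Hence $\limsup_j\frac1j\log_2\sup_KQ^j(\cdot,K)\geq\theta$. The densities \eqref{eq:density} for starting points in a compact set are comparable to one another, and $\cU_1$ is bounded. So the supremum over $K$ is comparable to the infimum, and there is $j$ such that
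\begin{equation}\label{eq:inf}
\inf_KQ^j(\cdot,K)>2^{j(\theta-\eta)}.
\end{equation}
By iteration, this proves \eqref{eq:theta} for all starting points.

\emph{Back to maps.} For $S$ large, \eqref{eq:limsup} is less than $S^{\theta+\eta}$. Likewise, \eqref{eq:inf} carries over to $Y$ when $\tau$ is small enough. We iterate these two bounds with the Markov property. The last incomplete step, and the times bounded away from $t_c$, only contribute constant factors.
\end{proof}

\subsection{Counting the cuts}

In this section, $x\preceq y$ means that $x\leq n^{C\eta}y$ for $n$ large, where $C$ does not depend on $\eta$. In the \emph{tame process}, a marked piece is discarded as soon as it fails to be tame.

\begin{lemma}\label{lem:first}
Start the tame process from a tame piece at time $s$. Then the mean number of cuts before time $t\leq t_1$ is $\preceq(\bar\tau(t)/\bar\tau(s))^{1+\theta}$.
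\end{lemma}

\begin{proof}
We use \eqref{eq:general} with $A=n^\eta$. Its last term is always negligible below, since $\|f\|_\infty$ is at most polynomial in $n$. For a tame piece at time $s\geq t_c/2$, Lemma \ref{lem:R} gives
\begin{equation}\label{eq:rate}
\int\frac{\rho_s(\mathrm dy')}{(w(y')+1/L)^2}\leq2|R_s'(\gamma_s+1/L)|\lesssim L^{1/\kappa}\big(1+L(s-t_c)_+^\kappa\big)^2\preceq\frac1{\bar\tau(s)}.
\end{equation}
We distinguish three periods of time, which are then put together by the branching property.

\smallskip
\noindent\emph{Critical window.} By \eqref{eq:general} with $f=1$ and \eqref{eq:rate}, a tame piece is cut at rate at most $n^{C\eta}/\tau_n$. Let $\tau_0:=n^{-C\eta}\tau_n$. By comparison with a Yule process, each piece present during $[t_c-\tau_0,t_c+\tau_0]$ gives rise to a bounded mean number of cuts in this interval.

\smallskip
\noindent\emph{Subcritical period $(s\geq t_c+\tau_0)$.} Here $s-t_c\succeq\bar\tau(s)$. Proposition \ref{prop:theta} gives $f_{s,t}\preceq\bar\tau(t)(\bar\tau(t)/\bar\tau(s))^\theta$, and we conclude by Theorem \ref{th:FK}, \eqref{eq:general} and \eqref{eq:rate}.

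\smallskip
\noindent\emph{Supercritical period $(t\leq t_c-\tau_0)$.} We must show that $H_{s,t}\preceq1$. Write $\sigma_r=t_c-r$ and $\sigma=\sigma_s$. By \eqref{eq:Umono},
\[J_{s,r}(y,y')\leq j_r(y)\,j_r(y'),\qquad\text{where}\quad j_r(y):=\E_y\Big[\exp\int_s^ru_{r'}(Y_{r'})\dd r'\Big].\]
Let $E_r$ be the event that $\gamma_r-|Y_r|\leq\lambda_r:=(B\sigma_r)^\kappa$. By Lemma \ref{lem:R}, if the constant $B$ is large, then $u_r(Y_r)\leq\eta/\sigma_r+(2/\sigma_r)\one_{E_r}$. The first term contributes a factor $\preceq1$ to $j_r$. We write the exponential of the second one as the integral of its derivative, which gives
\[j_r(y)\preceq1+\int_s^r\frac2{\sigma_{r'}}\Big(\frac{\sigma}{\sigma_{r'}}\Big)^2\P_y(E_{r'})\dd r'.\]
Apply \eqref{eq:biane} at the point $\gamma_r+\lambda_r$, for which $\varrho\asymp\sigma_r^{1/(\beta-1)}$ by \eqref{eq:lambda}. With $\varsigma(y):=(w(y)/\sigma)^{\beta-1}$, and since $1/(\beta-1)\geq2$, we obtain
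\[\P_y(E_r)\lesssim\frac{\sigma_r\varrho}{\sigma\varrho+w(y)}\lesssim\frac{\sigma_r}{\sigma}\min\Big(1,\frac{\sigma_r^2}{\varsigma(y)^2}\Big).\]
It follows that $j_r(y)\preceq1+\sigma/\max(\sigma_r,\varsigma(y))$. Integrating over $r$, we get
\[f_{s,t}(y,y')\preceq\sigma\big(1+\sigma/\varsigma(y')\big).\]
We insert this in \eqref{eq:general}. The first term contributes $\preceq\sigma|R_s'(\gamma_s)|=1$. For the second one, by Lemma \ref{lem:R}, the points with $w(y')\in[\lambda/2,\lambda]$ contribute
\[\preceq\sigma^2\Big(\frac\lambda\sigma\Big)^{1-\beta}\Big(\frac\lambda\sigma\Big)^{\beta+1}\frac1{(\lambda+1/L)^2}=\frac{\lambda^2}{(\lambda+1/L)^2}.\]
The sum over dyadic values of $\lambda$ is $O(\log n)$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $X$ be the number of cuts before time $t_1$ in the tame process started from a tame piece at time $s$. For every $m\geq1$ we have $\E[X^m]\preceq\bar\tau(s)^{-m(1+\theta)}$, where the constant in $\preceq$ depends on $m$.
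\end{lemma}

\begin{proof}
The case $m=1$ is Lemma \ref{lem:first}. For a given cut, let $X_1$ and $X_2$ be the numbers of later cuts in the two pieces that it creates. They are conditionally independent, and by telescoping,
\[X^m=\sum_{\text{cuts}}\big((1+X_1+X_2)^m-X_1^m-X_2^m\big).\]
By induction on $m$, the conditional mean of the term of a cut at time $t$ is $\preceq\bar\tau(t)^{-m(1+\theta)}$. We group the cuts according to the dyadic scale of $\bar\tau(t)$, and apply Lemma \ref{lem:first}.
\end{proof}

Observe that $\tau_n^{-(1+\theta)}=n^\chi$.

\begin{proposition}\label{prop:boundary}
Fix $\varepsilon>0$. Uniformly in $k$, the following event has negligible probability under $\P^{(k)}$ and under $\P^{(k)}_\bullet$: we have $\nE\leq n$, and two vertices on the boundary of the same piece, at time $0$ or $t_c$, are at distance more than $n^{\chi+\varepsilon}$ in $T$.
\end{proposition}

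\begin{proof}
By Lemma \ref{lem:tame}, we may assume that all pieces are tame up to time $t_1$. At this time they have perimeter $L\leq n^\eta$, and percolation is subcritical. It is proved in \cite[Section 5]{CR} that $(u^{k-1}\tilde q_k)$ is then admissible for some $u>1$. So the size of the boundary cluster of such a piece satisfies $\E[u^{\nV}]\leq C^L$, and it is at most $n^{2\eta}$ up to a negligible probability.

The distance between two marked corners is therefore at most $(X+1)(n^{2\eta}+1)$. There are polynomially many pairs of corners. We apply Lemma \ref{lem:moments} and Markov's inequality, choosing first $m$ large and then $\eta$ small. Finally, the density of $\P^{(k)}_\bullet$ with respect to $\P^{(k)}$ is at most $n+1$ on $\{\nE\leq n\}$.
\end{proof}

\section{The diameter of the minimal spanning tree}\label{sec:proof}

Given the degree $2k$ of its root face, a Boltzmann map has law $\P^{(k)}$. Conditioning on $\nE=n$ costs only a power of $n$. To prove Theorem \ref{th:main}, it is thus enough to show that
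\[\P^{(k)}\big(\nE\leq n,\ \diam T>n^{\chi+\varepsilon}\big)\qquad\text{and}\qquad\P^{(k)}\big(\nE\geq n,\ \diam T<n^{\chi-\varepsilon}\big)\]
are negligible, uniformly in $k$.

\subsection{Upper bound}

For $k\leq n$, the mean number of vertices under $\P^{(k)}$ is polynomial in $n$. By a union bound, it suffices to control the distance in $T$ from the root to the marked vertex $v$ under $\P^{(k)}_\bullet$.

We proceed in \emph{rounds}. A round starts from a pointed disc $\m$, and runs the exploration of Section \ref{sec:explo} at time $t_c$, with the root on the black arc. It ends when the component $\m'$ of $v$ is entirely black, entirely free, or reduced to $v$. By (E1), $\m'$ is again a pointed Boltzmann disc with i.i.d.\ labels, from which we start the next round.

\smallskip
\noindent\emph{Number of rounds.} If a round starts at half-perimeter $P$, then with probability bounded from below it contains $\gtrsim P^\beta$ peeling steps at half-perimeters of order $P$. This is Lemma \ref{lem:walk} for large $P$, and it is clear for bounded $P$. By Lemma \ref{lem:lyap} and optional stopping, each round multiplies the conditional mean of $h(P)^{-1/2}$ by at most $1-c$. Since $h\leq1$, the probability that there are more than $\log^2n$ rounds is negligible.

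\smallskip
\noindent\emph{One round.} Let $D=n^{\chi+\varepsilon/2}$. We may assume that the bound of Proposition \ref{prop:boundary}, with $\varepsilon/2$, holds in each of the successive discs. Write $d_\m$ for the distance in the minimal spanning tree of $\m$. By (E3), every black vertex is within distance $2D$ of the root.

Let $x$ be the last black vertex on the branch from the root to $v$. If $x\neq v$, let $x^+$ be the next vertex. By (E2), the edges after $x^+$ have been neither deleted nor relabelled. They therefore form a branch of the minimal spanning tree of $\m'$. If the edge $xx^+$ was deleted, then $x^+$ is on the boundary of $\m'$. Otherwise this edge also belongs to that tree, and $x$ is on the boundary of $\m'$. In all cases,
\[d_\m(\text{root},v)\leq3D+1+d_{\m'}(\text{root},v).\]
Summing over the rounds gives the upper bound.\qed

\subsection{Lower bound}

Fix a small $\varepsilon>0$. Let $K$ be large, $\tau:=K^{1-\beta}$ and $t:=t_c+\tau$. A cluster at time $t$ is \emph{long} if its minimal spanning tree has diameter at least $K^{\alpha\chi-\varepsilon}$. Let $\varphi(k)$ be the $\P^{(k)}$-probability that there is no long cluster avoiding the boundary vertices.

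\begin{lemma}\label{lem:trial}
For $K$ large and $k\in[K,2K]$, we have $\varphi(k)\leq1-K^{-\varepsilon}$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:cuts} with $n=\lfloor K^\alpha\rfloor$, so that $\tau_n\sim\tau$. Put $\xi:=\tau^{-\kappa}=K^\beta$.

By Lemma \ref{lem:walk}, with probability bounded from below, the exploration at time $t$ cuts off a free disc of perimeter $\asymp K$ which avoids the boundary. By (E2), all the edges leaving this disc are closed, so its clusters are clusters of the whole map. By Lemma \ref{lem:walk} again, with probability bounded from below, this disc has a piece at time $t$ with perimeter $L\geq c\xi$. We may also assume that $L\leq n^{\eta/2}\xi$, by the supermartingale of Lemma \ref{lem:tame} and the bound $(\gamma_t^*)^L/W_t(L)\geq e^{cL/\xi}$. This piece has law $\mathbb D_t(L)$. Mark two of its corners, in such a way that $i\asymp\xi$ and $i\leq j$.

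Let $I=I_t$ be as in Proposition \ref{prop:theta}. By Lemma \ref{lem:R}, the integral $\int(\gamma_t+1/\xi-y)^{-2}\rho_t(\mathrm dy)$ is of order $1/\tau$, while the points outside $I$ contribute $\lesssim A^{-1/\kappa}/\tau$. For $A$ large, this gives
\[\rho_t(I)\gtrsim\xi^{-2}/\tau.\]
For even $L_0\asymp\xi$, we also have $W_t(L_0)\lesssim\gamma_t^{L_0}\xi^{-2}|R_t'(\gamma_t+1/\xi)|\lesssim\gamma_t^{L_0}\rho_t(I)$. The ratio $\int_Iy^L\dd\rho_t/W_t(L)$ is nondecreasing in even $L$, so it is bounded from below. Finally, $\Phi_{i,j}(y,y')\gtrsim\xi^2y^L$ on $I\times I$. Theorem \ref{th:FK} and Proposition \ref{prop:theta} now yield
\[H_{t,t_1}(i,j)\gtrsim\xi^2\rho_t(I)\inf_{I\times I}f_{t,t_1}\gtrsim\tau^{-1-\theta+\eta}.\]

The same bound holds for the number $X$ of cuts in the tame process. Indeed, a discarded piece of perimeter $L'$ would have produced at most $\|f\|_\infty L'$ cuts on average, and it contributes at least $\exp(cL'\bar\tau^\kappa)$ to $S$, where $L'\bar\tau^\kappa\geq n^\eta$. By \eqref{eq:crude}, the initial value of $S$ is at most $\exp(Cn^{\eta/2})$. The mean number of lost cuts is thus negligible.

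By Lemma \ref{lem:moments} and the Paley--Zygmund inequality, $X\succeq\tau^{-1-\theta}=K^{\alpha\chi}$ with probability $\succeq1$. It remains to take $\eta$ small.
\end{proof}

We now boost this estimate. Consider the \emph{branching} peeling exploration, in which all the components are kept and peeled in turn, regardless of the labels. A cluster of a component which avoids the boundary of this component is also a cluster of the initial disc, and it avoids the initial boundary.

\begin{lemma}\label{lem:boost}
For $K$ large and $k>4K$, we have $\varphi(k)\leq\exp(-cK^{-1-\varepsilon}(k-4K))$.
\end{lemma}

\begin{proof}
Let $\lambda=cK^{-1-\varepsilon}$. Define $\psi(k)=1-K^{-\varepsilon}$ for $k\in[K,2K]$, and $\psi(k)=e^{-\lambda(k-4K)_+}$ otherwise. Peel the components with half-perimeter more than $4K$ until there are none left. Since $\varphi\leq\psi$ on $[0,4K]$, it suffices to show that the product of $\psi$ over the components is a supermartingale.

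Consider one step from $k>4K$. Let $\Delta$ be the increment of the half-perimeter of the larger component, truncated to $[-4K-1,K]$. The product is multiplied by at most $e^{-\lambda\Delta}$. With probability $\gtrsim K^{-\beta}$, the smaller component has half-perimeter in $[K,2K]$, and there is an additional factor $1-K^{-\varepsilon}$.

The sequence $\bar W$ is decreasing and convex, being a moment sequence, and it varies regularly. Hence $\bar W(k+j)/\bar W(k)=1+O(|j|/k)$ for $-k/2-1\leq j\leq k$. Since $\nu$ is centered with tails $O(j^{-\beta})$, we get $\E[\Delta]=O(K^{1-\beta})$ and $\E[\Delta^2]=O(K^{2-\beta})$. The mean factor is therefore at most $1+C\lambda K^{1-\beta}-c'K^{-\beta-\varepsilon}$, which is at most $1$ if $c$ is small.
\end{proof}

\begin{lemma}\label{lem:large}
Fix $\vartheta\in(0,1)$ and $k<N$. The $\P^{(k)}$-probability that $\nE\geq n$, and that all the components in the branching peeling exploration have half-perimeter less than $N$, is at most $2\exp(-cnN^{-\alpha-\vartheta/2})$.
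\end{lemma}

\begin{proof}
Let $g(k):=h(k)^{1-\vartheta}/\bar W(k)\asymp k^{\alpha+\vartheta/2}$ and $\Psi:=1+\delta g$, where $\delta=c_0N^{-\alpha-\vartheta/2}$ and $c_0$ is small. In particular, $1\leq\Psi\leq2$ on $[0,N)$.

Lemma \ref{lem:lyap} says that one peeling step from $k$ decreases the mean of the sum of $g$ over the components by $\gtrsim k^{-\beta}g(k)\asymp k^{(1+\vartheta)/2}$. The product of $\Psi$ over the components also contains a quadratic term, whose mean is
\[\delta^2\,\frac{r}{\bar W(k)}\sum_j\big(h(j)h(k-1-j)\big)^{1-\vartheta}\lesssim\delta^2k^{\beta+1+\vartheta}\leq c_0\delta k^{(1+\vartheta)/2}.\]
So the mean of this product after one step is at most $\Psi(k)-c\delta$. Each step deletes one edge. Thus $e^{c'\delta\times(\text{number of steps})}\prod\Psi$, killed when a half-perimeter reaches $N$, is a supermartingale. We conclude by Markov's inequality.
\end{proof}

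\begin{proof}[End of the proof of Theorem \ref{th:main}]
Take $N=n^{1/\alpha-\varepsilon}$, and define $K$ by $N=K^{1+2\varepsilon}$. Apply Lemma \ref{lem:large} with $\vartheta$ small. On $\{\nE\geq n\}$, up to a negligible probability, the exploration meets a component of half-perimeter at least $N$ (possibly the initial disc). By Lemma \ref{lem:boost}, the first such component contains a long cluster avoiding its boundary, up to a negligible probability. The minimal spanning tree of this cluster is contained in $T$, so that $\diam T\geq K^{\alpha\chi-\varepsilon}=n^{\chi-O(\varepsilon)}$.
\end{proof}

\section{Explicit bounds in the generic case}\label{sec:generic}

\begin{proof}[Proof of Proposition \ref{prop:bounds}]
Here $\beta=3/2$, $\kappa=3$ and $\chi=(1+\theta)/4$. With $\zeta=v^2$, we have $X_1=v^3-v^2$. The squares of the three roots of $v^3-v^2=X$ add up to $1$. Hence $G:=G_1=1-v_0^2$, where $v_0$ is the negative root, and $\cU_1=2G[y,y']$.

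\smallskip
\noindent\emph{Lower bound.} The Stieltjes transform of $\pi$ is $v^{-3}$, so that
\[\iint G[y,y']\dd\pi\dd\pi=\frac1{2i\pi}\oint G\,v^{-6}\dd X,\]
the contour being taken around $(-\infty,e_1]$. In the variable $v$, it runs from $\infty e^{-i\pi/3}$ to $\infty e^{i\pi/3}$ through $2/3$, and $v_0=\frac12\big(1-v-\sqrt{(1-v)(1+3v)}\big)$. We wrap the contour around the cut $[1,\infty)$, and substitute $v=1/(2x-1)$. By \eqref{eq:jensen},
\begin{align*}
\theta&\geq\frac1\pi\int_1^\infty(v-1)^{3/2}(1+3v)^{1/2}(3v-2)\frac{\mathrm dv}{v^5}\\
&=\frac8\pi\int_{1/2}^1(1-x)(5-4x)\sqrt{1-x^2}\dd x=8-\frac{27\sqrt3}{2\pi}.
\end{align*}

\noindent\emph{Upper bound.} By \eqref{eq:Umono}, we have $\cU_1(y,y')\leq G'(y)+G'(y')$. It thus suffices to show that the Feynman--Kac growth rate of a single particle in the potential $G'$ is less than $1/2$. Write $y=-Y$ with $Y=m^2(1+m)$ and $m\geq1/3$, so that $G'(y)=2/(2+3m)$.

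Let $\mathcal G$ be the generator of $s^{-3}\cY_s$ in the time $\log s$. Differentiating \eqref{eq:limkernel} shows that $k(y)=1/(X_1(\zeta)-y)$ satisfies $\mathcal Gk=3k-(\zeta+3X_1(\zeta))k^2$. We take $\zeta=4$, so that $X_1(\zeta)=4$, and $\phi=1+\frac54k$. This function is bounded from above and below, and
\[G'+\frac{\mathcal G\phi}{\phi}=\frac2{2+3m}+\frac{5(3Y-4)}{(4+Y)(21+4Y)}.\]
The right-hand side tends to $0$ as $m\to\infty$. It is less than $1/2$ if and only if
\[\big(12m^7+16m^6-4m^5+13m^4\big)+\big(-113m^3-134m^2+372m-88\big)>0.\]
On $[1/3,1]$, the first bracket is positive, and the second one is concave and positive at both ends. For $m=1+x\geq1$, the polynomial equals $74-23x+57x^2$ plus terms with positive coefficients, and is again positive. Hence $\sup(G'+\mathcal G\phi/\phi)<1/2$, and $\theta<1$.
\end{proof}

\end{document}
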